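\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lmm}[prop]{Lemma}
\newtheorem{innermthm}{Theorem}
\newenvironment{mthm}[1]{\renewcommand\theinnermthm{#1}\innermthm}{\endinnermthm}
\newtheorem{innermcor}{Corollary}
\newenvironment{mcor}[1]{\renewcommand\theinnermcor{#1}\innermcor}{\endinnermcor}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
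\newcommand{\U}{\mathcal{U}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\grom}[1]{\norm{#1}_{\mathrm{Grom}}}

\title{Isometric embeddings of free groups for scl}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a homomorphism between finitely generated free groups preserves the stable commutator length of all chains if and only if it is injective on first homology. We also prove the conjecture of Calegari and Walker that every embedding of the free group of rank two in a free group is isometric for scl. Both results come from a theorem about arbitrary countable groups: an $L^2$-independent free subgroup of finite rank is isometrically embedded for the relative Gromov seminorm. For such subgroups of closed surface groups, we determine the largest factor by which scl can drop. The method is to extend bounded cocycles by averaging over random spanning trees.
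\end{abstract}

\maketitle

\section{Introduction}

Let $w$ be a null-homologous loop in a space with fundamental group $G$. The \emph{stable commutator length} of $w$ records how efficiently its powers can be filled by surfaces:
\[
    \scl_G(w)=\inf_\Sigma\frac{-\chi^-(\Sigma)}{2n(\Sigma)}.
\]
Here $\Sigma$ is a compact oriented surface whose boundary wraps $n(\Sigma)\geq1$ times around $w$, and $\chi^-$ is the Euler characteristic with discs and spheres left out. The same formula makes sense for finite sums of loops, and defines a seminorm on the space $B_1(G;\R)$ of $1$-boundaries. Chains that are not boundaries have infinite $\scl$. In free groups, $\scl$ is rational and computable by a theorem of Calegari \cite{cal-rat}. Its rationality in closed surface groups is an open problem.

\subsection*{Isometries for scl}

No homomorphism increases $\scl$. Following Marchand \cite{mar}, we call an injective homomorphism an \emph{isometric embedding} if it preserves the $\scl$ of all $1$-boundaries, and a \emph{strong isometric embedding} if it preserves the $\scl$ of all $1$-chains.

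Apart from retracts, the known examples come from special constructions. Calegari \cite{cal-sails} dealt with the maps that raise each element of a free basis to a power, and Calegari and Walker \cite{cw} with maps satisfying a small cancellation condition, which holds generically. Chen \cite{chen} treated certain morphisms of graphs of groups, and Fournier-Facio \cite{ff} the embedding of a free group in its $\Q$-completion. The work closest to ours is \cite{mar}. There, Marchand proves that a map of free groups which is injective on $H_1$ is a strong isometric embedding, provided that it is induced by an inclusion of surfaces with boundary.

Injectivity on $H_1(-;\Q)$ is necessary for a strong isometric embedding. Our first result is that no surface is needed for the converse, and that the target does not have to be free.

\begin{mthm}{A}[Strong isometric embeddings]
Let $F$ be a free group of finite rank, and let $G$ be a finitely presented group with $H_2(G;\Q)=0$, for instance a free group of finite rank. A homomorphism $\varphi:F\to G$ is a strong isometric embedding for $\scl$ if and only if $\varphi_*:H_1(F;\Q)\to H_1(G;\Q)$ is injective.
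\end{mthm}

This can be seen as an analogue for $\scl$ of Stallings' theorem on lower central series \cite{stallings}. The assumption on $H_2$ cannot be removed, by \cite[Example 1.1]{mar}.

\subsection*{Isometries for the relative Gromov seminorm}

When $H_2(G;\Q)\neq0$, the surfaces bounding a chain $c$ fall into different classes of $H_2(G,c;\Q)$. Minimising within one class gives the \emph{relative Gromov seminorm} $\grom{\cdot}$. Marchand showed that it is preserved by inclusions of $\pi_1$-injective subsurfaces \cite[Theorem B]{mar}. He then showed the same for vertex groups of graphs of groups with amenable edge groups \cite{mar-bav}, using work of Bucher et al.\ \cite{bbfipp}.

These results rely on a splitting of the ambient group. We replace the splitting by a linear condition, due to Antol\'in and Jaikin-Zapirain \cite{aj}. A subgroup $H\leq G$ is \emph{$L^2$-independent} if its first $L^2$-homology injects into that of $G$ (Definition \ref{def:indep}).

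\begin{mthm}{B}[$L^2$-independent subgroups]
Let $G$ be a countable group and let $H\leq G$ be an $L^2$-independent free subgroup of finite rank. For every $c\in C_1(H;\Z)$, the map
\[
    \iota:H_2(H,c;\Q)\to H_2(G,c;\Q)
\]
is injective and preserves $\grom{\cdot}$. If moreover $H_2(G;\Q)=0$, then $H\hookrightarrow G$ is an isometric embedding for $\scl$.
\end{mthm}

Subsurfaces are $L^2$-independent (Lemma \ref{lem:subsurf}), so Theorem B contains every nontrivial case of Theorem B and Corollary C of \cite{mar}. It also applies to subgroups unrelated to any surface. Recall that a finitely generated subgroup of a free group is \emph{compressed} if no subgroup of smaller rank contains it. Fixed subgroups of automorphisms are examples \cite{dv}. Jaikin-Zapirain \cite{jz} proved that compressed subgroups are $L^2$-independent.

\begin{mcor}{C}[Compressed subgroups and rank two]\leavevmode
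\begin{enumerate}
    \item Every compressed subgroup of a free group of finite rank is isometrically embedded for $\scl$.
    \item Every injective homomorphism from the free group $F_2$ to a free group, or more generally to a residually free group, is an isometric embedding for $\scl$.
\end{enumerate}
\end{mcor}

For free targets, item (2) is the Isometry Conjecture of Calegari and Walker \cite{cw}. Our proof of it does not depend on \cite{jz}. The statement fails for $F_3$, since a proper finite index subgroup of a nonabelian free group is never isometrically embedded \cite[Proposition 2.9]{cw}.

\subsection*{Closed surfaces}

In a closed surface, $\scl$ itself can drop. Marchand's example \cite[Example 1.1]{mar} is a subsurface with fundamental group of rank $4$ in a surface of genus $3$, and the $\scl$ of its boundary is divided by at least $3$. We find the optimal bound for all ranks and genera. In particular, that example is the worst possible for its rank and genus.

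\begin{mthm}{D}[Sharp comparison in closed surface groups]
Let $S$ be a closed oriented surface of genus $g\geq2$, and let $H\leq\pi_1S$ be an $L^2$-independent free subgroup of finite rank $k\geq2$. For all $c\in B_1(H;\R)$,
\[
    \min\left\{1,\frac{2g-1-k}{k-1}\right\}\scl_H(c)\leq\scl_{\pi_1S}(c)\leq\scl_H(c).
\]
In particular, $H$ is isometrically embedded if $k\leq g$. If $H=\pi_1T$ for a subsurface $T$, then the first inequality is an equality for $c=\partial T$.
\end{mthm}

Independence forces $k\leq2g-1$, because $\pi_1S$ has first $L^2$-Betti number $2g-2$. Subsurfaces realise every rank in this range. For $k\leq g$, it follows that $\scl_{\pi_1S}$ is rational on integral boundaries in $H$. Unlike the chains treated by Forester and Malestein \cite{fm}, these are allowed to fill $S$. We do not settle rationality for all chains.

\subsection*{Strategy of proof}

We prove that a bounded cocycle on $H$ extends to $G$ with the same norm (Theorem \ref{thm:main}). Each coset $gH$ carries a copy of the Cayley tree of $H$. Suppose that all those copies lie in one $G$-invariant tree with vertex set $G$. A triple of points of $G$ then has three distinct projections to at most one coset, namely the one containing its median. We can therefore extend a cocycle by projecting to every coset and adding up the results, at no cost in norm. Sums of this kind appear in \cite{bbfipp,ho,fps}.

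Such a tree exists only if $H$ is a free factor. Instead, we use random spanning trees of large finite subgraphs of a Cayley graph of $G$, weighted so as to favour the edges of the cosets. The role of $L^2$-independence is to ensure that each of those edges is present with probability close to $1$. We do not know that the joint law of the projections of a triple becomes $G$-invariant in the limit. However, an alternating cocycle only sees the antisymmetric part of this law. That part is a determinant of electrical currents, and the limiting currents are invariant.

\subsection*{Outline of the paper}

Background is collected in \S\ref{sec:scl}. In \S\ref{sec:l2}, we give examples of $L^2$-independent subgroups and put independence in analytic form. The random trees and projections are constructed in \S\ref{sec:trees}. We prove Theorems A and B and Corollary C in \S\ref{sec:isom}, and Theorem D in \S\ref{sec:closed}. Consequences for extremal surfaces and quasimorphisms are recorded in \S\ref{sec:extr}.

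\section{Scl, bounded cohomology and the relative Gromov seminorm}\label{sec:scl}

\subsection{Stable commutator length}

Let $Y$ be a CW-complex with finitely many components and let $\gamma:\coprod S^1\to Y$ be a finite family of loops. An \emph{admissible surface} is a map $f:\Sigma\to Y$ from a compact oriented surface, together with a factorisation of $f_{|\partial\Sigma}$ through $\gamma$. We write $\scl_Y(\gamma)$ for the infimum of $-\chi^-(\Sigma)/2n$ over the admissible surfaces whose boundary has total degree $n\geq1$ over each circle. If $Y$ is connected, $G=\pi_1Y$, and $\gamma$ represents $c\in C_1(G;\Z)$, then this is $\scl_G(c)$. We use the following standard facts; see \cite[Chapter 2]{cal-scl}.
\begin{enumerate}[label=(S\arabic*)]
    \item\label{S1} The function $\scl$ is a seminorm on null-homologous chains, does not increase under continuous maps, and is additive over the components of $Y$. It is unchanged if the components are joined by arcs. (Compress an admissible surface along the preimages of the midpoints of the arcs.)
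    \item\label{S2} If $\tilde Y\to Y$ is a covering of finite degree $d$ and $\tilde\gamma$ is the full preimage of $\gamma$, then $\scl_{\tilde Y}(\tilde\gamma)=d\scl_Y(\gamma)$.
    \item\label{S3} (Bavard duality.) For $c\in B_1(G;\R)$, $\scl_G(c)$ is the supremum of $\phi(c)/2$ over homogeneous quasimorphisms $\phi$ of defect $D(\phi)\leq1$.
\end{enumerate}
By homogeneity and continuity, comparisons of $\scl$ only need to be checked on integral boundaries. A chain has finite $\scl$ exactly when it vanishes in $H_1(G;\R)$. Hence an isometric embedding is strong if and only if it is injective on $H_1(-;\Q)$.

\subsection{The relative Gromov seminorm}

Let $Y$ be a $K(G,1)$ and let $\gamma$ represent $c\in C_1(G;\Z)$. Then $H_2(G,c;\Q)$ denotes the second homology of the mapping cylinder of $\gamma$ relative to $\coprod S^1$. There is an exact sequence
\begin{equation}\label{eq:les}
    \textstyle0\to H_2(G;\Q)\to H_2(G,c;\Q)\xrightarrow{\partial}H_1\left(\coprod S^1;\Q\right)\to H_1(G;\Q).
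\end{equation}
For $\alpha\in H_2(G,c;\Q)$, one defines $\grom{\alpha}$ as the infimum of $-2\chi^-(\Sigma)/n$ over admissible surfaces representing $n\alpha$ with $n\geq1$ \cite[\S2.5]{mar}. This does not increase under homomorphisms. If $H_2(G;\Q)=0$ and $c$ is a boundary, then exactly one class $\alpha$ satisfies $\partial\alpha=[\coprod S^1]$, and for this class
\begin{equation}\label{eq:scl-grom}
    \scl_G(c)=\tfrac14\grom{\alpha}.
\end{equation}

\subsection{Duality}

The bounded cohomology $H^n_b(G;\R)$ and its seminorm are computed by the complex of bounded, alternating, $G$-invariant functions $G^{n+1}\to\R$ with the supremum norm \cite{frigerio}. The word \emph{cocycle} will refer to this complex. There is a pairing between $H^2_b(G;\R)$ and $H_2(G,c;\Q)$, natural with respect to homomorphisms, for which the following holds.

\begin{prop}[{Marchand \cite[Theorem A]{mar-bav}}]\label{prop:duality}
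If $G$ is countable and $\alpha\in H_2(G,c;\Q)$, then
\[
    \grom{\alpha}=\sup\left\{\langle u,\alpha\rangle\mid u\in H^2_b(G;\R),\ \norm{u}_\infty<1\right\}.
\]
\end{prop}

\section{\texorpdfstring{$L^2$}{L2}-independent subgroups}\label{sec:l2}

\subsection{Definition and approximation}

Let $G$ be a countable group. Let $\mathcal N(G)$ be the von Neumann algebra generated by the left regular representation on $\ell^2G$, with trace $\tr(a)=\langle a\delta_1,\delta_1\rangle$, and let $\U(G)$ be its algebra of affiliated operators. The ring $\U(G)$ is von Neumann regular and self-injective \cite{berberian}. Its modules have a dimension, which is additive in exact sequences. Finitely presented modules, such as kernels of matrices, are projective, and they vanish when their dimension does. A matrix over $\Z G$ has kernels of the same dimension over $\U(G)$ and over $\ell^2G$. See \cite[Chapter 8]{luck-book} for these facts.

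\begin{defi}[\cite{aj}]\label{def:indep}
A subgroup $H\leq G$ is \emph{$L^2$-independent} if the map $H_1(H;\U(G))\to H_1(G;\U(G))$ is injective.
\end{defi}

Write $I_G$ for the augmentation ideal of $\Z G$. The group $H_1(G;\U(G))$ is the kernel of $\U(G)\otimes_{\Z G}I_G\to\U(G)$, and similarly for $H$. So independence is equivalent to the injectivity of
\begin{equation}\label{eq:aug}
    \U(G)\otimes_{\Z H}I_H\to\U(G)\otimes_{\Z G}I_G.
\end{equation}
For free $G$, the definition in \cite{jz} uses Linnell's division subring of $\U(G)$. This is equivalent, as $\U(G)$ is a free module over it.

\begin{lmm}[Approximation]\label{lem:approx}
Let $Y$ be a finite connected $2$-complex, $R\subseteq Y$ a subgraph, and $\pi_1Y\to\Lambda$ a homomorphism to a countable group. Let $(\Lambda_j)$ be a decreasing sequence of finite index normal subgroups of $\Lambda$ with trivial intersection. For a $\Z\Lambda$-module $M$, let $K(M)$ be the kernel of $H_1(R;M)\to H_1(Y;M)$. Then $K(\U(\Lambda))=0$ if and only if
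\[
    \dim_\Q K\left(\Q[\Lambda/\Lambda_j]\right)=o\left([\Lambda:\Lambda_j]\right).
\]
\end{lmm}
\begin{proof}
There is an exact sequence $0\to H_2(Y;M)\to H_2(Y,R;M)\to K(M)\to0$, whose first two terms are kernels of matrices over $\Z\Lambda$. L\"uck's approximation theorem \cite{luck} states that the dimension of such a kernel over $\U(\Lambda)$ is the limit of its $\Q$-dimensions over $\Q[\Lambda/\Lambda_j]$, divided by $[\Lambda:\Lambda_j]$. The same therefore holds for $K$. Finally, $K(\U(\Lambda))$ is finitely presented, so it vanishes if and only if its dimension does.
\end{proof}

\subsection{Examples}

The next two lemmas are presumably familiar to experts, and the second one is a special case of \cite[Corollary 1.2]{jz}. We include short proofs.

\begin{lmm}[Subsurfaces]\label{lem:subsurf}
Let $S$ be a compact connected oriented surface, and let $T\subseteq S$ be a connected $\pi_1$-injective subsurface with $\partial T\neq\varnothing$ and $\pi_1T\neq1$. Then $\pi_1T$ is $L^2$-independent in $\pi_1S$.
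\end{lmm}
\begin{proof}
It suffices to show that $H_2(S,T;\U(\pi_1S))=0$. Push $T$ into the interior of $S$ and triangulate the pair. Let $\tilde T$ be the preimage of $T$ in the universal cover $\tilde S$. A square-summable $2$-cycle of $(\tilde S,\tilde T)$ is constant on each component of $\tilde S\smallsetminus\tilde T$. Each such component borders a component of $\partial\tilde T$, which is a line, so it contains infinitely many triangles. Hence the cycle is zero.
\end{proof}

\begin{lmm}[Rank two]\label{lem:rank2}
Every subgroup $H$ of rank two in a free group $F$ of finite rank is $L^2$-independent.
\end{lmm}
\begin{proof}
The kernel $K$ of $H_1(H;\ell^2F)\to H_1(F;\ell^2F)$ is the kernel of the Fox matrix of a basis of $H$. Linnell \cite{linnell} proved that kernels of matrices over $\Z F$ have integral dimension. Since $H_1(H;\ell^2F)$ has dimension $1$, it is enough to show that $K$ is a proper subspace.

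Represent $H\hookrightarrow F$ by an immersion of finite graphs $\Theta\to R$, and let $\tilde\Theta\to\Theta$ be the pullback of the universal cover $\tilde R$. Each component of $\tilde\Theta$ is a tree that embeds in $\tilde R$. The space $H_1(H;\ell^2F)\neq0$ consists of the square-summable $1$-cycles on $\tilde\Theta$. By restriction, there is a nonzero such cycle supported on one component, and its image in $\tilde R$ is nonzero.
\end{proof}

The hypotheses of Theorem A give independence in a quotient of $G$. The argument is in the spirit of Stallings \cite{stallings} and Cochran and Harvey \cite{ch}.

\begin{lmm}[Homological criterion]\label{lem:homol}
Let $F$ be free of finite rank, let $G$ be finitely presented with $H_2(G;\Q)=0$, and let $\varphi:F\to G$ be injective on $H_1(-;\Q)$. Then $G$ has a quotient $\Lambda$ in which $F$ embeds as an $L^2$-independent subgroup.
\end{lmm}
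\begin{proof}
Represent $\varphi$ by a map from a rose $R$ to a $K(G,1)$, and write $H_*(G,F;-)$ for the homology of the mapping cylinder relative to $R$. The groups $H_1(G,F;\Z)$ and $H_2(G,F;\Z)$ are finitely generated, and $H_2(G,F;\Q)=0$. So there is a prime $p$ with $H_2(G,F;\Fp)=0$.

Put $G_0=G$ and $G_{j+1}=[G_j,G_j]G_j^p$. Each $G/G_j$ is a finite $p$-group, so the module $\Fp[G/G_j]$ has a finite filtration with trivial quotients $\Fp$. It follows that $H_2(G,F;\Fp[G/G_j])=0$. Let $R_j\to R$ be the pullback of the cover corresponding to $G_j$. By Shapiro's lemma,
\[
    H_2(G_j;\Fp)=0\qquad\text{and}\qquad H_1(R_j;\Fp)\hookrightarrow H_1(G_j;\Fp).
\]
The first fact implies that $A_j=H_1(G_j;\Z)$ has no $p$-torsion, so its torsion elements vanish modulo $p$. By the second, no primitive element of $H_1(R_j;\Z)$ maps to a torsion element. Thus $H_1(R_j;\Q)\hookrightarrow H_1(G_j;\Q)$.

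Let $N=\bigcap_jG_j$, $\Lambda=G/N$ and $\Lambda_j=G_j/N$. The group $F^{(j)}=\varphi^{-1}(G_j)$ is the fundamental group of a component of $R_j$, so injectivity modulo $p$ gives $F^{(j+1)}=[F^{(j)},F^{(j)}](F^{(j)})^p$. Free groups are residually finite $p$-groups, so $\bigcap_jF^{(j)}=1$ and $F$ embeds in $\Lambda$. Moreover, $G_{j+i}$ maps into $p^iA_j$ for every $i$, so $N$ has finite image in $A_j$. Hence $H_1(G_j;\Q)=H_1(\Lambda_j;\Q)$, and we obtain
\begin{equation}\label{eq:finite-inj}
    H_1(F;\Q[\Lambda/\Lambda_j])\hookrightarrow H_1(\Lambda;\Q[\Lambda/\Lambda_j])\quad\text{for all }j.
\end{equation}

Take a presentation complex for $\Lambda$ containing $R$, and exhaust it by finite connected subcomplexes $Y_m\supseteq R$. The map \eqref{eq:finite-inj} factors through the homology of $Y_m$. So Lemma \ref{lem:approx} shows that $H_1(R;\U(\Lambda))\to H_1(Y_m;\U(\Lambda))$ is injective for each $m$. The direct limit of the targets is $H_1(\Lambda;\U(\Lambda))$.
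\end{proof}

\subsection{Potentials}

For $u:G\to\R$ and $s\in G$, write $\nabla_su(g)=u(gs)-u(g)$. We will use independence through the next lemma. The device of cutting down an unbounded cocycle by a projection comes from Peterson and Thom \cite{pt}.

\begin{lmm}[Potentials]\label{lem:potential}
Let $H\leq G$ be $L^2$-independent and free on a finite set $X$. For every $x\in X$ and $\eta>0$, there is a function $u:G\to\R$ such that
\begin{enumerate}
    \item $\nabla_su\in\ell^2G$ for all $s\in G$,
    \item $\nabla_yu=0$ for all $y\in X\smallsetminus\{x\}$, and
    \item $\norm{\nabla_xu-\delta_1}_2\leq\eta$.
\end{enumerate}
\end{lmm}
\begin{proof}
The source of \eqref{eq:aug} is a free left $\U(G)$-module on the elements $1\otimes(y-1)$ with $y\in X$. By self-injectivity, the coordinate corresponding to $x$ extends to a $\U(G)$-linear form on the target. Let $b(g)\in\U(G)$ be the value of this form on $1\otimes(g-1)$. Then
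\[
    b(gs)=b(g)+gb(s),\qquad b(x)=1,\qquad b(y)=0\ \text{ for }y\in X\smallsetminus\{x\}.
\]
Enumerate $G=\{g_1,g_2,\dots\}$. For each $i$, there is a spectral projection $P_i\in\mathcal N(G)$ of $|b(g_i)|$ such that $b(g_i)P_i$ is bounded and $\tr P_i\geq1-2^{-i}\eta^2$. Let $P$ be the infimum of the $P_i$. Every $b(g)P$ is bounded, and $\norm{\delta_1-P\delta_1}_2^2=1-\tr P\leq\eta^2$.

Put $\xi_g=(b(g)P)\delta_1\in\ell^2G$ and $u(g)=\operatorname{Re}\xi_g(1)$. From $\xi_{gs}=\xi_g+g\xi_s$ we get $\nabla_su(g)=\operatorname{Re}\xi_s(g^{-1})$. The three properties follow, since $\xi_y=0$ and $\xi_x=P\delta_1$.
\end{proof}

\section{Random spanning trees and projections}\label{sec:trees}

Given finite signed measures $\nu_1,\dots,\nu_m$ on one space, we write
\[
    \nu_1\wedge\dots\wedge\nu_m=\frac1{m!}\sum_{\sigma\in\mathfrak S_m}\operatorname{sgn}(\sigma)\,\nu_{\sigma(1)}\otimes\dots\otimes\nu_{\sigma(m)},
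\]
and $\norm{\cdot}$ denotes total variation. A wedge of Dirac masses has norm $1$ if their supports are pairwise distinct, and is zero otherwise.

Edges of graphs are oriented, with $\partial e=e^+-e^-$. We regard finite $1$-chains as signed measures on the set of edges. If $p$ and $q$ are vertices of a tree $\T$, then $\T[p,q]$ is the $1$-chain carried by the geodesic from $p$ to $q$. Its coefficients lie in $\{-1,0,1\}$.

\subsection{Finite graphs}

Consider a finite connected graph with a weight $w(e)>0$ on each edge. Its \emph{weighted spanning tree} is the random spanning tree $\T$ whose law is proportional to $w(\T)=\prod_{e\in\T}w(e)$. We equip $1$-chains with the inner product
\begin{equation}\label{eq:inner}
    \langle\theta,\theta'\rangle=\sum_e\frac{\theta(e)\theta'(e)}{w(e)}.
\end{equation}
The first item below goes back to Kirchhoff. The second is a case of the mean projection theorem of Kassel and L\'evy \cite[Theorem 5.9]{kl}.

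\begin{lmm}[Mean paths]\label{lem:mean}
Let $\T$ be the weighted spanning tree.
\begin{enumerate}
    \item The chain $\E\,\T[p,q]$ is orthogonal to all $1$-cycles.
    \item For any vertices $p_1,q_1,\dots,p_m,q_m$,
    \[
        \E\big(\T[p_1,q_1]\wedge\dots\wedge\T[p_m,q_m]\big)=\E\,\T[p_1,q_1]\wedge\dots\wedge\E\,\T[p_m,q_m].
    \]
\end{enumerate}
\end{lmm}
\begin{proof}
Let $B$ be the matrix of $\partial$ with the row of one vertex deleted, and let $W$ be the diagonal matrix of weights. A maximal square submatrix $B_\tau$ has determinant $\pm1$ if its set of columns $\tau$ is a spanning tree, and $0$ otherwise. For a spanning tree $\tau$, let $J_\tau$ be $B_\tau^{-1}$ completed by zero rows. Then $J_\tau(q-p)=\tau[p,q]$, where the coordinate of the deleted vertex is dropped from $q-p$.

For any matrix $M$ of the same size as $B$, the Cauchy--Binet formula gives
\[
    \det\big((B+M)WB^t\big)=\sum_{\tau\text{ spanning tree}}w(\tau)\det(1+MJ_\tau).
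\]
For $M=0$, this says that $\det(BWB^t)=\sum_\tau w(\tau)>0$. Set $J=WB^t(BWB^t)^{-1}$. Dividing the two identities yields
\[
    \det(1+MJ)=\E\det(1+MJ_\T).
\]
Choose edges $e_1,\dots,e_m$, viewed as column vectors, and take $M=z\sum_i(q_i-p_i)e_i^t$ for a scalar $z$. Using $\det(1+UV)=\det(1+VU)$ and comparing the coefficients of $z^m$, we find
\[
    \det\Big(\big(J(q_l-p_l)\big)(e_i)\Big)_{i,l}=\E\det\Big(\T[p_l,q_l](e_i)\Big)_{i,l}.
\]
For $m=1$, this reads $\E\,\T[p,q]=J(q-p)$. That chain is in the image of $WB^t$, so it is orthogonal to $\ker B$, which proves (1). For general $m$, the two sides are $m!$ times the values at $(e_1,\dots,e_m)$ of the two sides of (2).
\end{proof}

\subsection{Trees that contain the cosets}

For the rest of this section, $G$ is a countable group, and $H\leq G$ is $L^2$-independent and free on a finite set $X$.

Let $\Gamma$ be the graph with vertex set $G$ and with an edge $(g,s)$ from $g$ to $gs$ for every $g\in G$ and $s\in G\smallsetminus\{1\}$. Let $\Phi\subseteq\Gamma$ consist of all the vertices, together with the edges $(g,x)$ for $x\in X$. Then $\Phi$ is a forest, whose components are copies of the Cayley tree of $H$ on the cosets $gH$. The group $G$ acts on $\Gamma$ on the left and preserves $\Phi$.

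The chains $I_\eta[p,q]$ in the next proof are the free currents from the theory of uniform spanning forests \cite{blps}.

\begin{prop}[Almost containing $\Phi$]\label{prop:trees}
There is an exhaustion of $\Gamma$ by finite connected subgraphs $\Gamma_j$, and a choice of weights on each $\Gamma_j$, whose weighted spanning trees $\T_j$ have the following properties.
\begin{enumerate}
    \item For every edge $e$ of $\Phi$, $\PP(e\in\T_j)\to1$.
    \item For all $p,q\in G$ and every edge $e$ of $\Gamma$, the limit
    \[
        I[p,q](e)=\lim_{j\to\infty}\E\,\T_j[p,q](e)
    \]
    exists, and $I[gp,gq](ge)=I[p,q](e)$ for all $g\in G$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $0<\eta<1$. For each $x\in X$, let $u_x$ be given by Lemma \ref{lem:potential}. Put $w(s)=1$ for $s\in X$. For the other $s$, choose $w(s)>0$ so small that
\[
    \sum_{s\notin X}w(s)\norm{\nabla_su_x}_2^2\leq\eta\quad\text{for all }x\in X.
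\]
Give the edge $(g,s)$ the weight $w(s)$. The finite $1$-chains on $\Gamma$ complete to a Hilbert space under \eqref{eq:inner}, on which $G$ acts by isometries. Let $Z$ be the closure of the space of finite $1$-cycles. Let $I_\eta[p,q]$ be the orthogonal projection to $Z^\perp$ of a path from $p$ to $q$. It does not depend on the path, so $I_\eta[gp,gq]=gI_\eta[p,q]$.

Let $e=(1,x)$ with $x\in X$. The linear form $\theta\mapsto\sum_f\theta(f)\big(u_x(f^+)-u_x(f^-)\big)$ has squared norm
\[
    \sum_sw(s)\norm{\nabla_su_x}_2^2\leq(1+\eta)^2+\eta.
\]
It vanishes on $Z$, and its value on $e$ is at least $1-\eta$. Since $w(e)=1$, it follows that
\begin{equation}\label{eq:resistance}
    I_\eta[e^-,e^+](e)=\operatorname{dist}(e,Z)^2\geq\frac{(1-\eta)^2}{(1+\eta)^2+\eta}.
\end{equation}
By invariance, \eqref{eq:resistance} holds for all edges $e$ of $\Phi$.

Fix an increasing exhaustion of $\Gamma$ by finite connected subgraphs $\Delta_n$. Let $Z_n$ be the cycle space of $\Delta_n$, and let $\T_{\eta,n}$ be its weighted spanning tree. The chain $\E\,\T_{\eta,n}[p,q]$ has boundary $q-p$. By Lemma \ref{lem:mean}(1), for large $n$ it is the projection to $Z_n^\perp$ of a fixed path from $p$ to $q$. The spaces $Z_n$ increase and their union is dense in $Z$, so
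\[
    \E\,\T_{\eta,n}[p,q]\xrightarrow[n\to\infty]{}I_\eta[p,q].
\]
In particular, $|I_\eta[p,q](e)|\leq1$ for every edge $e$.

There are countably many triples $(p,q,e)$. We can thus choose $\eta_j\to0$ so that every $I_{\eta_j}[p,q](e)$ converges, and the limit $I$ is $G$-invariant. Then choose an increasing sequence $n_j$ such that $\T_j=\T_{\eta_j,n_j}$ satisfies
\[
    \left|\E\,\T_j[p,q](e)-I_{\eta_j}[p,q](e)\right|\leq1/j
\]
for the first $j$ triples. This proves (2). Finally, $\PP(e\in\T_j)=\E\,\T_j[e^-,e^+](e)$, so (1) follows from \eqref{eq:resistance}.
\end{proof}

\subsection{Projections to the cosets}

Let $\overline H=H\sqcup\partial H$ be the end compactification of the Cayley tree of $H$. It is the inverse limit of the vertex sets of the finite subtrees, under nearest point projections. The measure $\mu_{g^{-1}p}$ below plays the role of the projection of $p$ to the coset $gH$.

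\begin{prop}[Projections]\label{prop:proj}
There is a family $(\mu_p)_{p\in G}$ of Borel probability measures on $\overline H$ such that:
\begin{enumerate}
    \item $\mu_{hp}=h\mu_p$ and $\mu_h=\delta_h$ for all $h\in H$ and $p\in G$.
    \item For all $n\geq2$ and $p_0,\dots,p_n\in G$,
    \[
        \sum_{gH\in G/H}\norm{\mu_{g^{-1}p_0}\wedge\dots\wedge\mu_{g^{-1}p_n}}\leq1.
    \]
\end{enumerate}
\end{prop}
\begin{proof}
Let $\T_j$ be as in Proposition \ref{prop:trees}. Fix a finite subtree $A\subseteq\Phi$ and a vertex $a$ of $A$. For $p\in G$ and $j$ large, consider the random signed measure
\[
    \nu_j(p)=\delta_a+\partial\big(\T_j[a,p]_{|A}\big)
\]
on the vertices of $A$, where $\theta_{|A}$ is the restriction of a chain $\theta$ to the edges of $A$. Its norm is bounded in terms of $A$ only. The event $A\subseteq\T_j$ has probability tending to $1$. On this event, $\nu_j(p)$ is the Dirac mass at the vertex $\pi_A(p)$ of $A$ that is nearest to $p$ in $\T_j$. Therefore
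\[
    \mu_p^A:=\delta_a+\partial\big(I[a,p]_{|A}\big)=\lim_j\E\,\nu_j(p)
\]
is the limit of the laws of $\pi_A(p)$, conditioned on $A\subseteq\T_j$.

This last description has several consequences. The measure $\mu^A_p$ is a probability measure and does not depend on $a$. It equals $\delta_p$ if $p\in A$. If $A\subseteq A'$, then the projection $A'\to A$ sends $\mu_p^{A'}$ to $\mu_p^A$. On the other hand, the formula in terms of $I$ shows that $\mu_{gp}^{gA}=g\mu_p^A$ for all $g\in G$. Letting $A$ range over the finite subtrees of the Cayley tree of $H$, the measures $\mu_p^A$ thus define a probability measure $\mu_p$ on $\overline H$, and (1) holds.

We turn to (2). Expand $\nu_j(p_0)\wedge\dots\wedge\nu_j(p_n)$ by multilinearity. Each term is either deterministic, or the image under a fixed linear map of a wedge of some of the paths $\T_j[a,p_i]$. By Lemma \ref{lem:mean}(2), expectation commutes with the wedge product, so
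\[
    \mu^A_{p_0}\wedge\dots\wedge\mu^A_{p_n}=\lim_j\E\big(\nu_j(p_0)\wedge\dots\wedge\nu_j(p_n)\big).
\]
Let $D_j(A)$ be the event that $A\subseteq\T_j$ and that $\pi_A(p_0),\dots,\pi_A(p_n)$ are pairwise distinct. When $A\subseteq\T_j$, the wedge on the right has norm $1$ if $D_j(A)$ occurs and is zero otherwise. When $A\not\subseteq\T_j$, its norm is bounded independently of $j$. Hence
\[
    \norm{\mu^A_{p_0}\wedge\dots\wedge\mu^A_{p_n}}\leq\liminf_j\PP\big(D_j(A)\big).
\]

If $D_j(A)$ occurs, then the median of $p_0,p_1,p_2$ in $\T_j$ is the median of their projections, so it lies in $A$. Consequently, if $A_1,\dots,A_m$ are pairwise disjoint finite subtrees of $\Phi$, then the events $D_j(A_l)$ are mutually exclusive, and
\begin{equation}\label{eq:disjoint}
    \sum_{l=1}^m\norm{\mu^{A_l}_{p_0}\wedge\dots\wedge\mu^{A_l}_{p_n}}\leq1.
\end{equation}
Take distinct cosets $g_1H,\dots,g_mH$ and put $A_l=g_lB_N$, where $B_N$ is the ball of radius $N$ about $1$ in the Cayley tree of $H$. The $l$-th term of \eqref{eq:disjoint} is the norm of the image of $\mu_{g_l^{-1}p_0}\wedge\dots\wedge\mu_{g_l^{-1}p_n}$ under the projection $\overline H{}^{\,n+1}\to B_N^{n+1}$. These projections generate the Borel $\sigma$-algebra, so the term converges to the norm of that measure as $N\to\infty$. Since the cosets were arbitrary, (2) follows.
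\end{proof}

\section{Isometries for scl and the relative Gromov seminorm}\label{sec:isom}

\subsection{Main theorem}

All our isometry results rest on the following extension theorem.

\begin{thm}\label{thm:main}
Let $G$ be a countable group, let $H\leq G$ be an $L^2$-independent free subgroup of finite rank, and let $n\geq2$. Every bounded alternating $n$-cocycle $\beta$ on $H$ is the restriction of a bounded alternating $n$-cocycle $\tilde\beta$ on $G$ with $\|\tilde\beta\|_\infty=\norm\beta_\infty$.
\end{thm}
\begin{proof}
We first extend $\beta$ to probability measures on $\overline H$, by the usual averaging along rays. For $\xi\in\overline H$ and $N\geq1$, define a finitely supported probability measure $m_N(\xi)$ on $H$ as follows. If $\xi\in H$, it is $\delta_\xi$. If $\xi\in\partial H$, it is uniform on the first $N$ vertices of the ray from $1$ to $\xi$. The rays from $1$ and from $h$ to a given end merge within $|h|$ steps, so
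\[
    \norm{m_N(h\xi)-hm_N(\xi)}\leq2|h|/N\quad\text{for all }h\in H\text{ and }\xi\in\overline H.
\]
Extend $\beta$ multilinearly and set $\beta_N(\xi_0,\dots,\xi_n)=\beta(m_N(\xi_0),\dots,m_N(\xi_n))$. This function is Borel, alternating, and bounded by $\norm\beta_\infty$, and it satisfies the cocycle identity. Moreover, $\norm{h\beta_N-\beta_N}_\infty\to0$ for every $h\in H$.

Fix a nonprincipal ultrafilter $\omega$ on the integers $N\geq1$. For Borel probability measures $\nu_0,\dots,\nu_n$ on $\overline H$, put
\[
    \hat\beta(\nu_0,\dots,\nu_n)=\lim_\omega\int\beta_N\,d(\nu_0\otimes\dots\otimes\nu_n).
\]
Then $\hat\beta$ is alternating and $H$-invariant, satisfies the cocycle identity, and agrees with $\beta$ on Dirac masses at points of $H$. As $\beta_N$ is alternating, the tensor product in the integral can be replaced with the wedge product. This gives
\begin{equation}\label{eq:hat}
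    |\hat\beta(\nu_0,\dots,\nu_n)|\leq\norm\beta_\infty\norm{\nu_0\wedge\dots\wedge\nu_n}.
\end{equation}

With the measures of Proposition \ref{prop:proj}, we now define
\[
    \tilde\beta(p_0,\dots,p_n)=\sum_{gH\in G/H}\hat\beta\left(\mu_{g^{-1}p_0},\dots,\mu_{g^{-1}p_n}\right).
\]
Each term depends only on the coset $gH$, by Proposition \ref{prop:proj}(1) and the invariance of $\hat\beta$. By \eqref{eq:hat} and Proposition \ref{prop:proj}(2), the sum converges absolutely and $\|\tilde\beta\|_\infty\leq\norm\beta_\infty$. Each term is alternating and satisfies the cocycle identity, and translating the $p_i$ by an element of $G$ permutes the terms. So $\tilde\beta$ is a cocycle on $G$.

Finally, let $h_0,\dots,h_n\in H$. If two of them coincide, then both $\beta$ and $\tilde\beta$ vanish on this tuple. Otherwise, the coset $H$ contributes $1$ to the sum in Proposition \ref{prop:proj}(2), so all the other cosets contribute $0$. By \eqref{eq:hat},
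\[
    \tilde\beta(h_0,\dots,h_n)=\hat\beta(\delta_{h_0},\dots,\delta_{h_n})=\beta(h_0,\dots,h_n).\qedhere
\]
\end{proof}

\subsection{Isometric embeddings}

\begin{proof}[Proof of Theorem B]
Since $H_2(H;\Q)=0$, the boundary map on $H_2(H,c;\Q)$ is injective by \eqref{eq:les}. It factors through $\iota$, so $\iota$ is injective.

Let $\alpha\in H_2(H,c;\Q)$, and let $u\in H^2_b(H;\R)$ have norm less than $1$. Represent $u$ by a cocycle of norm less than $1$. By Theorem \ref{thm:main}, $u$ is the restriction of a class $\tilde u\in H^2_b(G;\R)$ of norm less than $1$. Proposition \ref{prop:duality} in $G$ gives
\[
    \langle u,\alpha\rangle=\langle\tilde u,\iota\alpha\rangle\leq\grom{\iota\alpha}.
\]
Taking the supremum over $u$, we get $\grom\alpha\leq\grom{\iota\alpha}$. The opposite inequality is monotonicity. The last assertion follows by applying \eqref{eq:scl-grom} in $H$ and in $G$.
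\end{proof}

\begin{proof}[Proof of Theorem A]
The condition is necessary, because a strong isometric embedding sends chains of infinite $\scl$ to chains of infinite $\scl$.

Conversely, suppose that $\varphi_*$ is injective, and let $\psi:G\to\Lambda$ be the quotient given by Lemma \ref{lem:homol}. Then $\psi\varphi$ is injective, and so is $\varphi$. Let $c\in B_1(F;\Z)$, and let $\alpha\in H_2(F,c;\Q)$ satisfy $\partial\alpha=[\coprod S^1]$. By Theorem B in $\Lambda$ and monotonicity,
\[
    \grom\alpha=\grom{\psi_*\varphi_*\alpha}\leq\grom{\varphi_*\alpha}\leq\grom\alpha.
\]
Now \eqref{eq:scl-grom} gives $\scl_G(\varphi(c))=\scl_F(c)$. So $\varphi$ is an isometric embedding, and it is strong because it is injective on $H_1(-;\Q)$.
\end{proof}

\begin{proof}[Proof of Corollary C]
A finitely generated subgroup of a free group is compressed if and only if it is $L^2$-independent \cite[Corollary 1.2]{jz}. Hence (1) follows from Theorem B.

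For (2), let $\varphi:F_2\to G$ be injective with $G$ residually free. Choose a homomorphism $\psi$ from $G$ to a free group $F$ that does not kill the image of the commutator of the two generators. After retracting onto a free factor, we may assume that $F$ has finite rank. The image of $\psi\varphi$ is free, nonabelian and generated by two elements, so $\psi\varphi$ is injective by the Hopf property. By Lemma \ref{lem:rank2} and Theorem B, every $c\in B_1(F_2;\R)$ satisfies
\[
    \scl_{F_2}(c)=\scl_F(\psi\varphi(c))\leq\scl_G(\varphi(c))\leq\scl_{F_2}(c).\qedhere
\]
\end{proof}

\begin{rmk}
Neither independence nor freeness can be omitted from Theorem B. A subgroup $F_3\leq F_2$ of index two is free but is not isometrically embedded. The subgroup $F_3\times\Z\leq F_2\times\Z$ is $L^2$-independent, because its $L^2$-homology vanishes. Yet it does not preserve $\grom\cdot$, since both groups retract onto their first factors.

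On the other hand, independence is not necessary for an isometric embedding that is not required to be strong. Indeed, a random homomorphism $F_3\to F_2$ is isometric with high probability \cite{cw}.
\end{rmk}

\section{Closed surfaces}\label{sec:closed}

We deduce Theorem D from Theorem A, applied in large finite covers.

\subsection{Two preliminary lemmas}

\begin{lmm}[Rank at most the genus]\label{lem:lagr}
Let $S$ be a closed oriented surface of genus $g$ and let $F$ be free of rank at most $g$. If $\varphi:F\to\pi_1S$ is injective on $H_1(-;\Q)$, then it is a strong isometric embedding for $\scl$.
\end{lmm}
\begin{proof}
Let $V\subseteq H_1(S;\Q)$ be a subspace of dimension $g$ containing the image of $\varphi_*$. The intersection form has some rank $2m$ on $V$. So there is a symplectic basis $(a_i,b_i)$ of $H_1(S;\Q)$ such that $V$ is spanned by $a_1,b_1,\dots,a_m,b_m$ and $a_{2m+1},\dots,a_g$. The vectors
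\[
    a_i+a_{m+i},\quad b_i-b_{m+i}\quad(1\leq i\leq m),\qquad b_{2m+1},\dots,b_g
\]
span a Lagrangian $L$ with $L\cap V=0$.

The mapping class group surjects onto $\mathrm{Sp}_{2g}(\Z)$, which acts transitively on rational Lagrangians. We can therefore identify $S$ with the boundary of a handlebody so that the induced map $\psi:\pi_1S\to F_g$ has kernel $L$ on $H_1(-;\Q)$. By Theorem A, $\psi\varphi$ is a strong isometric embedding. By monotonicity, so is $\varphi$.
\end{proof}

\begin{lmm}[Deleting edges]\label{lem:delete}
Let $\Theta$ be a finite graph and let $\Theta'$ be a subgraph containing a maximal forest. Let $\rho:\Theta\to\Theta'$ be a retraction sending every edge outside $\Theta'$ into that forest. Suppose that $\gamma$ is a null-homologous family of edge loops that crosses the edges outside $\Theta'$ a total of $N$ times. Then $\scl_\Theta(\gamma-\rho\gamma)\leq N/2$.
\end{lmm}
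\begin{proof}
By \ref{S1}, we may assume that $\Theta$ is connected. The edges outside the forest form a basis of $\pi_1\Theta$, and $\rho$ erases the letters that are not in $\Theta'$. A homogeneous quasimorphism $\phi$ is a class function, so for any such letter $t$ and any words $u,v$,
\[
    \left|\phi(ut^{\pm1}v)-\phi(uv)\mp\phi(t)\right|\leq D(\phi).
\]
Erase the $N$ letters of $\gamma$ one at a time. Each letter has total exponent zero in $\gamma$, so the terms $\phi(t)$ cancel, and $|\phi(\gamma)-\phi(\rho\gamma)|\leq ND(\phi)$. We conclude with \ref{S3}.
\end{proof}

\subsection{The sharp comparison}

\begin{proof}[Proof of Theorem D]
The second inequality is monotonicity. For the first, write $G=\pi_1S$ and let $c\in B_1(H;\Z)$. Represent $H\hookrightarrow G$ by a cellular map $R\to S$, where $R$ is a rose with $k$ petals. Represent $c$ by a family $\gamma$ of edge loops in $R$. Put
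\[
    \lambda=\min\left\{1,\frac{g-1}{k-1}\right\}.
\]
We have to show that $\scl_G(c)\geq(2\lambda-1)\scl_H(c)$.

Let $G_j$ be the intersection of all subgroups of $G$ of index at most $j$, and let $d_j=[G:G_j]$. The corresponding cover $S_j\to S$ has genus $g_j=(g-1)d_j+1$. Its pullback $R_j\to R$ has $m_j=[G:HG_j]$ components, each of degree $d_j/m_j=[H:H\cap G_j]$ over $R$. Since $G$ is residually finite and $H$ is infinite, $m_j=o(d_j)$. Since $H$ is free, it has infinite index in $G$. It is also an intersection of finite index subgroups by Scott's theorem \cite{scott}, so $m_j\to\infty$.

Let $R_j^+$ be a union of $\lfloor\lambda m_j\rfloor$ components of $R_j$, and let $R_j^-$ be the union of the others. Let $\gamma_j^\pm$ be the full preimage of $\gamma$ in $R_j^\pm$. By \ref{S2},
\begin{equation}\label{eq:pm}
\begin{aligned}
    \scl_{R_j^+}(\gamma_j^+)&=\lambda d_j\scl_H(c)+o(d_j),\\
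    \scl_{R_j^-}(\gamma_j^-)&=(1-\lambda)d_j\scl_H(c)+o(d_j).
\end{aligned}
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
    \scl_{S_j}(\gamma_j^+)\geq\scl_{R_j^+}(\gamma_j^+)-o(d_j).
\end{equation}

To prove this, note first that
\[
    \dim H_1(R_j^+;\Q)\leq(k-1)\lambda d_j+m_j\leq g_j+o(d_j).
\]
Moreover, the kernel of $H_1(R_j^+;\Q)\to H_1(S_j;\Q)$ has dimension $o(d_j)$. This follows from the independence of $H$ and Lemma \ref{lem:approx}, applied to the mapping cylinder of $R\to S$. The edges outside a maximal forest of $R_j^+$ index a basis of $H_1(R_j^+;\Q)$. By deleting $o(d_j)$ of them, we thus obtain a subgraph $R_j'$ such that $H_1(R_j';\Q)$ has dimension at most $g_j$ and injects into $H_1(S_j;\Q)$.

Let $\gamma_j'$ be the image of $\gamma_j^+$ under the retraction $R_j^+\to R_j'$ of Lemma \ref{lem:delete}. The family $\gamma_j^+$ is null-homologous, and the number of times that it crosses any given edge is at most the total length of $\gamma$. Hence
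\begin{equation}\label{eq:error}
    \scl_{S_j}(\gamma_j^+-\gamma_j')\leq\scl_{R_j^+}(\gamma_j^+-\gamma_j')=o(d_j).
\end{equation}
Join the components of $R_j'$ by arcs, without creating cycles, and extend the map to $S_j$ over those arcs. Then \ref{S1} and Lemma \ref{lem:lagr} give
\[
    \scl_{S_j}(\gamma_j')=\scl_{R_j'}(\gamma_j')\geq\scl_{R_j^+}(\gamma_j').
\]
Together with \eqref{eq:error} and the triangle inequality, this proves \eqref{eq:claim}.

Combining \ref{S2}, \eqref{eq:pm} and \eqref{eq:claim}, we obtain
\begin{align*}
    d_j\scl_G(c)=\scl_{S_j}(\gamma_j^++\gamma_j^-)&\geq\scl_{S_j}(\gamma_j^+)-\scl_{R_j^-}(\gamma_j^-)\\
    &\geq(2\lambda-1)d_j\scl_H(c)-o(d_j).
\end{align*}
Dividing by $d_j$ and letting $j\to\infty$ gives the first inequality.

Finally, suppose that $H=\pi_1T$ and $c=\partial T$. Then $\scl_H(c)=-\chi(T)/2=(k-1)/2$, because a compact oriented surface of negative Euler characteristic is extremal for its own boundary \cite[Lemma 4.62]{cal-scl}. The closure of $S\smallsetminus T$, with reversed orientation, also bounds $c$. It has no disc component, and its Euler characteristic is $-(2g-1-k)$. So $\scl_G(c)\leq\frac12\min\{k-1,\,2g-1-k\}$, which matches the lower bound.
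\end{proof}

\section{Extremal surfaces and quasimorphisms}\label{sec:extr}

An admissible surface is \emph{extremal} if it attains the infimum defining $\scl$. Once an embedding of a free group is known to be isometric, both sides of Bavard duality can be transported along it.

\begin{cor}
Let $H\hookrightarrow G$ be an isometric embedding provided by Theorem A, Theorem B, Corollary C, or Theorem D with $k\leq g$.
\begin{enumerate}
    \item For every $c\in B_1(H;\Z)$, some admissible surface is extremal for both $\scl_H(c)$ and $\scl_G(c)$. In particular, $\scl_G(c)$ is rational.
    \item Every homogeneous quasimorphism on $H$ is, up to adding a homomorphism, the restriction of a homogeneous quasimorphism on $G$ with the same defect. In the setting of Theorem A, no homomorphism needs to be added.
\end{enumerate}
\end{cor}
\begin{proof}
Since $H$ is free, $c$ has an extremal surface in $H$ by Calegari's theorem \cite{cal-rat}. This surface is still extremal in $G$ because $\scl_G(c)=\scl_H(c)$. Item (2) holds for any isometric embedding, by Bavard duality and the Hahn--Banach theorem; see \cite[Corollary 2.4]{ff} and the remark that follows it.
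\end{proof}

Closed oriented surface groups are residually free \cite{baumslag}. By Corollary C, these conclusions therefore apply to every free subgroup of rank two in such a group, whether or not it is carried by a proper subsurface.

\end{document}
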